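# Odd Khovanov homology and the integral Heegaard Floer homology of branched double covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a spectral sequence from reduced odd Khovanov homology to the integral Heegaard Floer homology of the branched double cover, as conjectured by Ozsváth, Rasmussen and Szabó. Its pages are link invariants.

## 1. Introduction

Ozsváth, Rasmussen and Szabó introduced odd Khovanov homology as the expected second page of an integral lift of the Ozsváth–Szabó spectral sequence, and conjectured that such a lift exists [ORS, §1]. We prove their conjecture:

**Theorem 1.** *Let $D$ be a diagram of a nonempty oriented link $L$, and let $Y$ be the double cover of $S^3$ branched along the mirror of $L$. There is a filtered complex $\mathcal C(D)$ of finitely generated free abelian groups whose $E_1$ page is the reduced odd Khovanov complex of $D$ and whose homology is $\widehat{HF}(Y;\mathbb Z)$. Thus there is a spectral sequence*
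$$E_2=\widetilde{Kh}_{\mathrm{odd}}(L;\mathbb Z)\ \Longrightarrow\ \widehat{HF}(Y;\mathbb Z).$$
*The spectral sequence of $\mathcal C(D)\otimes\mathbb F_2$ is the one constructed by Ozsváth and Szabó.*

When $\det L=0$, the group $\widehat{HF}(Y;\mathbb Z)$ depends on a system of orientations, and we mean the canonical one [AM]. Tensoring $\mathcal C(D)$ with any field $\Bbbk$ gives
$$\dim\widehat{HF}(Y;\Bbbk)\le\dim\widetilde{Kh}_{\mathrm{odd}}(L;\Bbbk).$$

**Theorem 2.** *From the $E_2$ page on, the isomorphism type of the spectral sequence of Theorem 1 depends only on $L$.*

The spectral sequence over $\mathbb F_2$ is due to Ozsváth and Szabó [OS2]. Baldwin showed that its pages are invariants [Ba], and Baldwin, Hedden and Lobb gave a more conceptual proof [BHL]. Bloom constructed a monopole analogue over $\mathbb F_2$ [Bl]. Over $\mathbb Z$, spectral sequences from odd Khovanov homology were found by Scaduto for framed instanton homology [Sc], by Daemi for plane Floer homology [Da], and by Beier for a lift of Szabó's combinatorial complex [Be]. The closest work on the Heegaard Floer side is that of Abouzaid and Manolescu, who put the theory over $\mathbb Z$ on a canonical footing and proved the surgery triangle there [AM]. To our knowledge the conjecture has remained open.

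Our strategy comes from Lawson, Lipshitz and Sarkar's proof that Khovanov spectra are functorial [LLS]. They localize to bridge tangles. By duality, morphisms between two such tangles are computed by the homology of a link. When that link is an unlink, the extremal group is $\mathbb Z$, so maps are determined up to sign without being computed. We apply this to handlebodies, which are the branched double covers of bridge tangles. The resulting rigidity lets us move any face of the cube of resolutions, together with its signs, to a diagram with two crossings. We never have to evaluate the sign of a holomorphic polygon.

Section 2 collects background, and Section 3 explains the two obstacles to lifting the argument over $\mathbb F_2$. Section 4 attaches a filtered complex to a 3-manifold with torus boundary components. Section 5 proves the rigidity statements, which show that this complex is independent of choices. Theorem 1 is proved in Section 6 and Theorem 2 in Section 7.

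## 2. Background and conventions

*Wherein we* recall the **odd Khovanov complex**, list the **Floer-theoretic foundations** that we quote, and fix terminology for **filtered twisted complexes**.

### 2.1. Odd Khovanov homology

Let $D\subset S^2\subset S^3$ have $n$ crossings, each decorated with an arrow. For $v\in\{0,1\}^n$, let $D_v$ be the corresponding resolution and $|v|=\sum v_i$. Let $V_v$ be the free abelian group on the circles of $D_v$, and let $W_v\subset V_v$ consist of the elements whose coefficients sum to zero.

An edge $v\to w$ of the cube gives a map $f_{vw}\colon\Lambda^*W_v\to\Lambda^*W_w$.

- For a merge, $f_{vw}$ is induced by $V_v\to V_w$.
- For a split, $f_{vw}(\omega)=(a_1-a_2)\wedge\tilde\omega$. Here $\tilde\omega$ is any lift of $\omega$, and $a_1,a_2$ are the new circles, ordered by the arrow.

A two-dimensional face is a *ladybug* if its two crossing arcs have interleaved endpoints on one circle of the initial resolution. Both composites around a ladybug vanish. Ignoring the other circles, there are two ladybugs with arrows up to isotopy of $S^2$. They are called types $\mathsf X$ and $\mathsf Y$, and reversing one arrow exchanges them. Around any other face both composites are nonzero. They are equal (type $\mathsf C$) or opposite (type $\mathsf A$).

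Given signs $\epsilon$ on the edges, write $\epsilon(F)$ for their product around a face $F$. We call $\epsilon$ an *edge assignment of type $\mathsf X$* if $\epsilon(F)=1$ on faces of types $\mathsf A,\mathsf X$ and $\epsilon(F)=-1$ on faces of types $\mathsf C,\mathsf Y$. Exchanging $\mathsf X$ and $\mathsf Y$ defines type $\mathsf Y$.

For an edge assignment of either type,
$$\Big(\bigoplus_v\Lambda^*W_v,\ \sum\epsilon_{vw}f_{vw}\Big)$$
is the reduced odd Khovanov complex, and its homology is $\widetilde{Kh}_{\mathrm{odd}}(L)$ [ORS, §§2, 4]. (See also [Pu] for the comparison of the two types.) The homological degree is $|v|-n_-$, where $n_-$ is the number of negative crossings.

Using $V_v$ in place of $W_v$ gives the unreduced complex, with homology $Kh_{\mathrm{odd}}(L)$. It is also the reduced complex of $D\sqcup O$, where $O$ is a crossingless circle.

### 2.2. Heegaard Floer homology over the integers

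Let $\Sigma$ be a closed oriented surface of genus $g\geq1$ with a basepoint $z$, and let $M=\mathrm{Sym}^g(\Sigma\setminus z)$. A cut system $\alpha\subset\Sigma\setminus z$ gives a torus $\mathbb T_\alpha\subset M$. After an isotopy of $\alpha$, this torus is an exact Lagrangian for a suitable exact symplectic form [Pe], [HLS].

Give each torus an orientation and the Spin structure of its Lie group framing. These tori are objects of a $\mathbb Z/2$-graded Fukaya category $\mathcal F(\Sigma)$ over $\mathbb Z$ [Se, Chapter II]. We denote the object by $\alpha$, and we also allow it to be twisted by a local system with monodromy $\pm1$. Write $HF(\alpha,\beta)$ for the homology of $\hom(\alpha,\beta)$, and $Y(\alpha,\beta)$ for the 3-manifold with Heegaard diagram $(\Sigma,\alpha,\beta,z)$.

We quote four facts.

**(F1)** There is an isomorphism $HF(\alpha,\beta)\cong\widehat{HF}(Y(\alpha,\beta);\mathbb Z)$, and $HF(\alpha,\alpha)\cong H^*(\mathbb T_\alpha)$ as a ring. Modulo 2, the $A_\infty$ operations are the usual Heegaard Floer polygon counts [OS1], [Pe], [AM].

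**(F2)** If $\alpha$ and $\alpha'$ bound the same handlebody, then a generator of the top Maslov degree of $HF(\alpha,\alpha')$ is an isomorphism. Composition with it preserves relative Maslov degrees [OS1], [Pe], [AM].

**(F3)** A class in $H_1(\Sigma)\cong H^1(M)$ restricts to an element of each $HF(\alpha,\alpha)$, and these elements graded-commute with all morphisms. Precomposition therefore makes $HF(\alpha,\beta)$ a right module over $\Lambda^*H_1(Y(\alpha,\beta))$. This is the homology action of [OS1]. Composition with an even morphism, on either side, is linear over $\Lambda^*H_1(\Sigma)$.

**(F4)** If $\Sigma=\Sigma_1\#\Sigma_2$ with $z$ on the neck, there is an $A_\infty$ bifunctor
$$\boxtimes\colon\mathcal F(\Sigma_1)\times\mathcal F(\Sigma_2)\to\mathcal F(\Sigma),\qquad \alpha_1\boxtimes\alpha_2=\alpha_1\cup\alpha_2 .$$
It induces quasi-isomorphisms
$$\hom(\alpha_1,\beta_1)\otimes\hom(\alpha_2,\beta_2)\to\hom(\alpha_1\boxtimes\alpha_2,\beta_1\boxtimes\beta_2).$$
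On homology these respect composition, the homology action and relative Maslov degrees. Indeed, a polygon with boundary on such tori has multiplicity zero along the neck, so it lies in the product of the two symmetric products. The statement is then the Künneth theorem for Fukaya categories [GPS].

**Lemma 2.1.** *If $Y(\alpha,\beta)\cong\#^kS^1\times S^2$, then the top Maslov degree of $HF(\alpha,\beta)$ is infinite cyclic. A generator $\theta$ of it freely generates $HF(\alpha,\beta)$ over $\Lambda^*H_1(Y(\alpha,\beta))$.*

*Proof.* By Waldhausen's theorem [W], the Heegaard splitting is a connected sum of genus one splittings of $S^3$ and $S^1\times S^2$. By (F2)–(F4), it suffices to treat these. In the first case the group is $\mathbb Z$. In the second it is $H^*(S^1)$, with $\theta=1$. ∎

We call $\theta$ a *top class*. It is unique up to sign.

### 2.3. Filtrations

All filtrations are finite and decreasing, so $d_r$ raises the filtration degree by $r$. Fix signs $\sigma_{vw}$ on the edges of $\{0,1\}^n$ with $\sigma(F)=-1$ for every face $F$.

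A *cubical complex* is a twisted complex over $\mathcal F(\Sigma)$ with terms $\beta_v[-|v|]$, for $v\in\{0,1\}^n$, subject to two conditions:

- its differential strictly increases $|v|$;
- the part increasing $|v|$ by one represents $\sum\sigma_{vw}\Theta_{vw}$, where the $\Theta_{vw}\in HF(\beta_v,\beta_w)$ form a commutative cube of even morphisms.

We call $(\beta_v,\Theta_{vw})$ the *underlying cube*. Morphism complexes between cubical complexes are filtered by the change in $|v|$. Their $E_1$ pages, with the differential $d_1$, depend only on the underlying cubes.

**Lemma 2.2.** *Suppose that the $E_2$ page of a filtered complex is concentrated in filtration degree $0$. Then every $d_1$-cycle in $E_1^0$ is the leading term of a cycle in filtration $0$. If the graded pieces, $E_1$ and $E_2$ are also finitely generated and free, then every homomorphism $E_2\to\mathbb Z$ is induced by a filtered chain map to $\mathbb Z$.*

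*Proof.* The differentials $d_r$ with $r\ge2$ vanish, which gives the first statement. For the second, apply the first to the dual complex. ∎

## 3. The argument over $\mathbb F_2$ and what it leaves undetermined

*Wherein we* isolate **two sign problems**, and indicate how **localization** disposes of them.

This section is only motivation. Ozsváth and Szabó first construct a filtered complex by counting polygons, and then identify the maps along the edges of the cube. Each step raises a question over $\mathbb Z$.

The relations in the first step hold because certain triangles occur in pairs. With signs, such a pair need not cancel. A local system can force cancellation, but it may change Floer homology: for $S^1\times S^2$, it replaces $\mathbb Z^2$ by $\mathbb Z/2$. The vertices of the cube are connected sums of copies of $S^1\times S^2$, so we cannot afford to twist them. We put the whole twist on the branched cover of the link itself, where it turns out to be trivial.

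The second problem is more serious. Suppose that every edge map is known up to sign. The equation $d_1^2=0$ then determines the product of the signs around faces of types $\mathsf A$ and $\mathsf C$. It says nothing about ladybugs, where both composites vanish. Yet odd Khovanov homology requires a single rule for all the ladybugs in the cube.

So we must compare ladybugs lying in different parts of the cube. We do so by showing that a face, with its signs, is an invariant of a 3-manifold with two boundary tori.

## 4. Filtered complexes for manifolds with torus boundary

*Wherein we* prove the **exact triangle in genus one**, take its **tensor powers**, and compute the **total homology**.

### 4.1. The punctured torus

A *triad* on an oriented torus is a triple of slopes $(\gamma_\infty,\gamma_0,\gamma_1)$ that can be oriented so that
$$\gamma_\infty\cdot\gamma_0=\gamma_0\cdot\gamma_1=\gamma_1\cdot\gamma_\infty=-1.$$
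Exact representatives meeting pairwise once cut the torus into two triangles and a hexagon, with $z$ in the hexagon.

Name the intersection points
$$a\in\hom(\gamma_0,\gamma_1),\qquad b\in\hom(\gamma_1,\gamma_\infty),\qquad c\in\hom(\gamma_\infty,\gamma_0).$$
Write $a^\vee,b^\vee,c^\vee$ for the same points viewed as morphisms in the opposite direction. By Poincaré duality, composing any one of $a,b,c$ with its dual, in either order, gives a generator of $H^1$ of the relevant circle.

Orient the curves so that $a$ is even. Let $\Gamma$ be the cubical complex $\gamma_0\xrightarrow{a}\gamma_1$.

**Lemma 4.1.** *There is a sign $\eta$ such that $\Gamma$ is isomorphic, up to shift, to the curve $\gamma_\infty^\eta$ obtained by giving $\gamma_\infty$ monodromy $\eta$.*

*Proof.* We add signs to the model computation of [OS2, §4]; compare [AM]. The product $b\circ a$ counts the two triangles, each with coefficient $\pm1$. Their sides on $\gamma_\infty$ are complementary arcs. Hence $b\circ a=0$ for one choice of $\eta$, which we fix.

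Now $c\circ b$ is a multiple of $a^\vee$, and $(c\circ b)\circ a=0$. Since $a^\vee\circ a\neq0$, we get $c\circ b=0$. The same argument applied to $(a\circ c)\circ b$ gives $a\circ c=0$. The three groups containing these products have rank one at the chain level, so the products vanish as chains. Therefore $b$ and $c$ define closed morphisms $f\colon\Gamma\to\gamma_\infty^\eta$ and $h\colon\gamma_\infty^\eta\to\Gamma$.

Each of $m_3(b,a,c)$, $m_3(c,b,a)$ and $m_3(a,c,b)$ is a multiple of the unit of one of the three curves. The coefficient counts the triangles whose boundary passes through a generic point of that curve. There is exactly one such triangle, so the coefficient is $\pm1$.

Thus $f\circ h=\pm1$, and $h\circ f$ is triangular with diagonal entries $\pm1$. Both composites are invertible, so $f$ is an isomorphism. ∎

### 4.2. Splittings

Let $N$ be a compact, connected, oriented 3-manifold whose boundary consists of $n$ tori, each with a triad. For $v\in\{0,1,\infty\}^n$, let $N(v)$ be the corresponding Dehn filling. Abbreviate $N(\infty,\dots,\infty)$ to $N(\infty)$.

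**Definition 4.2.** A *splitting* $\mathcal H$ of $N$ consists of:

1. a pointed surface $(\Sigma,z)$ of genus $g$ dividing $N$ into a handlebody and a compression body, the latter containing $\partial N$;
2. a cut system $\alpha$ for the handlebody;
3. a decomposition of the compression body as a boundary connected sum of $n$ copies of $T^2\times[0,1]$ and $g-n$ solid tori, with $z$ in the connected sum region.

The decomposition writes $\Sigma$ as a connected sum of $g$ tori. The first $n$ carry the triads, and the others carry meridians $\delta_1,\dots,\delta_{g-n}$. Put
$$\beta_v=\gamma_{v_1}\boxtimes\dots\boxtimes\gamma_{v_n}\boxtimes\delta_1\boxtimes\dots\boxtimes\delta_{g-n},$$
so that $Y(\alpha,\beta_v)=N(v)$. An $A_\infty$ bifunctor extends to twisted complexes, so we may also form
$$\mathfrak B=\Gamma^{\boxtimes n}\boxtimes\delta_1\boxtimes\dots\boxtimes\delta_{g-n}.$$

After rescaling its terms by signs, $\mathfrak B$ is a cubical complex. Its edge maps are the top classes
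$$\Theta_{vw}=1\otimes\dots\otimes a\otimes\dots\otimes1 .$$
By (F4), the composite of two consecutive edges is again a top class, and in particular is nonzero.

Define
$$\mathcal C(\mathcal H)=\hom(\alpha,\mathfrak B),\qquad Q(v)=HF(\alpha,\beta_v)\quad\text{for }v\in\{0,1\}^n.$$
By (F3), composition with the $\Theta_{vw}$ makes $Q=Q(\mathcal H)$ a commutative cube of right $\Lambda^*H_1(N)$-modules. The $E_1$ page of $\mathcal C(\mathcal H)$ is its total complex, formed with the signs $\sigma$.

If we fill some of the boundary tori along slopes $0$ or $1$, then $\mathcal H$ becomes a splitting of the filled manifold. Its cube is the corresponding face of $Q$.

**Proposition 4.3.** *Suppose that the cores of the $n$ filling solid tori sum to zero in $H_1(N(\infty);\mathbb Z/2)$. Then the homology of $\mathcal C(\mathcal H)$ is $\widehat{HF}(N(\infty);\mathbb Z)$.*

*Proof.* By Lemma 4.1 and (F4), $\mathfrak B$ is isomorphic up to shift to the torus $\beta_{\infty,\dots,\infty}$ with monodromy $\eta$ around each of its first $n$ circles. If $\eta=1$, we are done by (F1).

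Suppose that $\eta=-1$. The cores bound a mod 2 chain, so there is a class $\xi\in H^1(N;\mathbb Z/2)$ taking the value $1$ on each slope $\gamma_\infty$. Its restriction to $\Sigma$ vanishes on the $\alpha$-curves and on the $\delta_j$, since these curves bound disks in $N$.

The class $\xi$ defines a local system on $M$. Tensoring two objects with a local system defined on all of $M$ does not change the complex of morphisms between them. This one fixes $\alpha$ and removes the twist from $\beta_{\infty,\dots,\infty}$. ∎

## 5. Rigidity

*Wherein we* show that $\mathfrak B$ is **determined by its underlying cube**, and deduce **independence of the splitting** and a **connected sum formula**.

### 5.1. Lifting isomorphisms of cubes

The next lemma plays the part of the rigidity of bridge tangles in [LLS, §6.1].

**Lemma 5.1.** *Let $\mathfrak B$ come from a splitting, and let $\mathfrak B'$ be any cubical complex. Suppose that even isomorphisms $\theta_v\in HF(\beta_v,\beta_v')$ identify the underlying cubes. Then $\sum\theta_v$ is the leading term of a closed, filtered morphism $\mathfrak B\to\mathfrak B'$. The same holds over $\mathbb F_2$.*

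*Proof.* The $\theta_v$ identify the $E_1$ page of $\hom(\mathfrak B,\mathfrak B')$ with that of $\hom(\mathfrak B,\mathfrak B)$. By (F4), the latter is the tensor product of $H^*(S^1)^{\otimes(g-n)}$ with $n$ copies of the complex
$$HF(\gamma_1,\gamma_0)\longrightarrow HF(\gamma_0,\gamma_0)\oplus HF(\gamma_1,\gamma_1)\longrightarrow HF(\gamma_0,\gamma_1),$$
which lies in filtration degrees $-1,0,1$.

The first map sends $a^\vee$ to $(\pm a^\vee a,\pm aa^\vee)$, so it is split injective. The second sends $(1,0)$ to $\pm a$, so it is surjective. Hence this complex is homotopy equivalent to $\mathbb Z^2$ in filtration degree $0$.

It follows that the $E_2$ page of $\hom(\mathfrak B,\mathfrak B')$ is concentrated in filtration degree $0$. The element $\sum\theta_v$ is a $d_1$-cycle, so Lemma 2.2 applies. ∎

The three-term complex is the Floer-theoretic counterpart of the reduced Khovanov complex of a crossing glued to its mirror. Its homology lies in a single degree because that diagram represents an unlink.

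### 5.2. Independence of choices

Call two filtered complexes $\mathcal C(\mathcal H)$ and $\mathcal C(\mathcal H')$ *equivalent* if they are joined by a zigzag of filtered chain maps inducing isomorphisms of the cubes of modules $Q$. We require these isomorphisms to preserve top classes up to sign at every vertex where Lemma 2.1 applies. We allow an overall parity shift, which may replace the action of $H_1(N)$ by its negative. An equivalence identifies the spectral sequences from $E_1$ on.

**Proposition 5.2.** *Up to equivalence, $\mathcal C(\mathcal H)$ depends only on $N$ and its triads.*

*Proof.* By the Reidemeister–Singer theorem, any two surfaces as in Definition 4.2 become isotopic after stabilization; compare [OS3, §4]. So there are three changes to consider.

*Changing $\alpha$.* Precompose with a cycle representing the isomorphism of (F2). This is a filtered chain map. It induces an isomorphism of cubes, which is linear by (F3).

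*Changing the decomposition of the compression body.* Let $\mathfrak B'$ be the new cubical complex. The cut systems $\beta_v$ and $\beta'_v$ bound the same handlebody, namely the compression body filled along the slopes $v$. So a top class $\theta_v\in HF(\beta_v,\beta_v')$ is an isomorphism.

For an edge $v\to w$, both $\theta_w\Theta_{vw}$ and $\Theta'_{vw}\theta_v$ are top classes of $HF(\beta_v,\beta'_w)$. By Lemma 2.1 they agree up to sign. In particular all the $\theta_v$ have the same parity, which we may take to be even.

Both cubes commute, and the composites around their faces are nonzero. So the signs just found multiply to $1$ around each face. They therefore form a coboundary on the cube, and we can remove them by changing the signs of the $\theta_v$. Lemma 5.1 now gives a closed filtered morphism $\mathfrak B\to\mathfrak B'$. Composition with it is the required chain map.

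*Stabilization.* Stabilize near $z$. The new torus carries two curves that meet once. By (F4), the effect is to tensor $\mathcal C(\mathcal H)$ with $\mathbb Z$. ∎

From now on we write $\mathcal C(N)$ and $Q(N)$.

**Proposition 5.3.** *The complex $\mathcal C(N_1\#N_2)$ is equivalent to $\mathcal C(N_1)\otimes\mathcal C(N_2)$. In particular, $Q(N_1\#N_2)$ is the graded tensor product of the cubes of modules $Q(N_1)$ and $Q(N_2)$.*

*Proof.* Form the connected sum of two splittings at their basepoints. Its cubical complex has the same underlying cube as $\mathfrak B_1\boxtimes\mathfrak B_2$, so Lemma 5.1 identifies the two. By (F4), the filtered chain map
$$\hom(\alpha_1,\mathfrak B_1)\otimes\hom(\alpha_2,\mathfrak B_2)\to\hom(\alpha_1\boxtimes\alpha_2,\mathfrak B_1\boxtimes\mathfrak B_2)$$
induces the stated isomorphism on $E_1$. ∎

## 6. The first page

*Wherein we* compute the **edges** and the **ladybug faces** from diagrams with one and two crossings, and prove **the conjecture**.

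### 6.1. Vertices

Remove a small ball around each crossing of $D$. Let $N_D$ be the double cover of the complement, branched along the remaining arcs.

Each boundary torus has three distinguished slopes. They correspond to the crossing of the mirror diagram, the $0$-resolution and the $1$-resolution, and in this order they form a triad [OS2, §2]. Thus $N_D(\infty)=Y$. For $v\in\{0,1\}^n$, the filling $N_D(v)$ is the double cover branched along the unlink $D_v$, which is a connected sum of copies of $S^1\times S^2$.

Define $\mathcal C(D)=\mathcal C(N_D)$, with its filtration shifted down by $n_-$.

The sphere $S^2$ containing $D$ divides $S^3$ into an upper and a lower ball. Away from the crossing balls, the cover is trivial over the interior of the upper ball. Choose one of its two sheets.

Given points $p,q\in D$ outside the crossing balls, join $q$ to $p$ by a path through the upper ball. Follow its lift in the chosen sheet, and return along its other lift. This loop defines a class $[p,q]\in H_1(N_D)$, and $[p,q]+[q,r]=[p,r]$.

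For each $v$, these classes give the standard isomorphism $W_v\cong H_1(N_D(v))$; compare [OS2, §6], [Sc] and [MW2]. It sends the circle through $p$ minus the circle through $q$ to the image of $[p,q]$.

Choose top classes $\theta_v\in Q(v)$. By Lemma 2.1, the map
$$\varphi_v\colon\Lambda^*W_v\to Q(v),\qquad\omega\mapsto\theta_v\cdot\omega$$
is an isomorphism.

We will use the following observation twice. Suppose that $D'$ consists of a connected diagram $D_0$ and $m$ crossingless circles. Each of these circles bounds a disk in $S^2$ missing $D_0$. Removing them, innermost first, gives
$$N_{D'}\cong N_{D_0}\,\#\,\big(\#^mS^1\times S^2\big).\tag{6.1}$$
For $p,q\in D_0$, the loop $[p,q]$ can be taken in the first summand, where it is the class of the same name.

### 6.2. Edges and faces

**Lemma 6.1.** *For each edge $v\to w$, there is a sign $\epsilon_{vw}$ such that*
$$\Theta_{vw}\circ\varphi_v=\epsilon_{vw}\,\varphi_w\circ f_{vw}.$$

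*Proof.* Both sides are linear over the exterior algebra generated by the classes $[p,q]$. So it suffices to show that $\theta_v$ maps to $\pm\theta_w$ for a merge, and to $\pm\theta_w\cdot(a_1-a_2)$ for a split.

The edge is the cube of the one-crossing diagram $D'$ obtained by resolving all the other crossings. By (6.1) and Propositions 5.2 and 5.3, we may discard the crossingless circles of $D'$. The remaining diagram is a figure-eight curve, and its manifold is a solid torus. We compute with the genus one splitting.

For a merge, the $0$-filling is $S^1\times S^2$, so $\alpha=\gamma_0$. The edge map $HF(\gamma_0,\gamma_0)\to HF(\gamma_0,\gamma_1)$ sends the top class $1$ to the generator $a$.

For a split, $\alpha=\gamma_1$. The edge map $HF(\gamma_1,\gamma_0)\to HF(\gamma_1,\gamma_1)$ sends $a^\vee$ to $aa^\vee$, which generates $H^1(\gamma_1)$. This is the top class times a generator of $H_1(S^1\times S^2)$, and $a_1-a_2$ is such a generator. ∎

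The product $\epsilon(F)$ around a face does not depend on the choice of top classes, since each vertex of $F$ lies on two of its edges.

**Lemma 6.2.** *There is a sign $s$, independent of $D$, such that $\epsilon(F)=s$ for every face of type $\mathsf X$ and $\epsilon(F)=-s$ for every face of type $\mathsf Y$.*

*Proof.* A ladybug face $F$ is the cube of a two-crossing diagram $D'$. This diagram consists of a connected diagram $D_0$ and some crossingless circles.

The face has two merge edges and two split edges. By the proof of Lemma 6.1, the sign $\epsilon(F)$ is determined by the following data:

- the commutative square of modules $Q(N_{D'})$;
- its top classes, up to sign;
- the two classes $\kappa_1,\kappa_2\in H_1(N_{D'})$ of the form $[p,q]$ that represent $a_1-a_2$ for the two splits.

Negating both $\kappa_1$ and $\kappa_2$ changes the signs of both split edges, so it leaves $\epsilon(F)$ unchanged. Hence neither the choice of sheet nor a parity shift matters. By Proposition 5.2, the sign $\epsilon(F)$ does not depend on the splitting of $N_{D'}$.

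By (6.1) and Proposition 5.3,
$$Q(N_{D'})\cong Q(N_{D_0})\otimes\widehat{HF}(\#^mS^1\times S^2).$$
Top classes are tensor products of top classes, and the edge maps and the $\kappa_i$ act on the first factor. Any Koszul sign arising from the second factor occurs once on each split edge. Therefore $\epsilon(F)$ equals the corresponding sign for $D_0$.

Up to isotopy of $S^2$, the diagram $D_0$ with its arrows is determined by its type. Such an isotopy extends to $S^3$ preserving the upper ball. It therefore identifies the manifolds $N_{D_0}$, their triads, and the pairs $\pm(\kappa_1,\kappa_2)$. So $\epsilon(F)$ depends only on the type of $F$.

Finally, reversing one arrow exchanges the types and negates exactly one of the $\kappa_i$. It therefore negates $\epsilon(F)$. ∎

### 6.3. The spectral sequence

*Proof of Theorem 1.* The cube $Q$ commutes. Since the composites around faces of types $\mathsf C$ and $\mathsf A$ are nonzero, Lemma 6.1 forces $\epsilon(F)=1$ in type $\mathsf C$ and $\epsilon(F)=-1$ in type $\mathsf A$.

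Under the isomorphisms $\varphi_v$, the differential $d_1$ is $\sum\sigma_{vw}\epsilon_{vw}f_{vw}$. By Lemma 6.2, the products of $\sigma\epsilon$ around faces of types $\mathsf A,\mathsf C,\mathsf X,\mathsf Y$ are
$$1,\qquad -1,\qquad -s,\qquad s,$$
respectively. So $\sigma\epsilon$ is an edge assignment, of type $\mathsf X$ if $s=-1$ and of type $\mathsf Y$ if $s=1$. Hence $E_1$ is the reduced odd Khovanov complex.

To compute the homology of $\mathcal C(D)$, we verify the hypothesis of Proposition 4.3. Let $L'$ be the mirror of $L$. The core of the $i$th filling solid torus is the preimage in $Y$ of the vertical arc $x_i$ joining the two strands at the $i$th crossing. Its class is the image of $x_i$ under the transfer
$$H_1(S^3,L';\mathbb Z/2)\to H_1(Y;\mathbb Z/2),$$
which sends a simplex to the sum of its two lifts.

The boundary map identifies the source with $\widetilde H_0(L';\mathbb Z/2)$. Each component of $L'$ crosses the union of the other components an even number of times, so it contains an even number of endpoints of the $x_i$. Thus $\sum x_i=0$, and Proposition 4.3 gives $H_*(\mathcal C(D))\cong\widehat{HF}(Y;\mathbb Z)$.

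Lastly, the filtered complex of [OS2, §4] has the form $\hom(\alpha,\mathfrak B')$, where $\mathfrak B'$ is a cubical complex over $\mathbb F_2$ whose edges are top classes; see [LOT] for this formulation. Lemma 5.1 identifies its spectral sequence with that of $\mathcal C(D)\otimes\mathbb F_2$. ∎

## 7. Invariance

*Wherein we* write a Reidemeister move in terms of **saddles** and the **extremal classes of unlinks**, and lift each of these to the spectral sequence.

The decomposition used here follows Baldwin, Hedden and Lobb [BHL], and is an instance of the zigzag identity in [LLS, §5.2]. We also use the following theorem of Migdail and Wehrli [MW1]: the map on $Kh_{\mathrm{odd}}$ induced by a link cobordism in $\mathbb R^3\times[0,1]$ is an isotopy invariant up to sign. Turning diagrams over exchanges the two types of edge assignment, so the theorem holds for either type.

Write $E(D)$ for the spectral sequence of $\mathcal C(D)$, and put $E'(D)=E(D\sqcup O)$. The first page of $E'(D)$ is the unreduced odd Khovanov complex of $D$.

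### 7.1. Three operations

*Disjoint union.* The diagram $D\sqcup D_1\sqcup O$ is the connected sum of $D\sqcup O$ and $D_1\sqcup O$ along the two copies of $O$. By Proposition 5.3, $E'(D\sqcup D_1)$ is the spectral sequence of
$$\mathcal C(D\sqcup O)\otimes\mathcal C(D_1\sqcup O).$$
On the first page this is the usual tensor decomposition of the exterior algebras, up to signs. In particular, it respects the quantum grading of each factor.

*Saddles.* Two diagrams related by a saddle are the two resolutions of an extra crossing. The morphism $a\colon\gamma_0\to\gamma_1$ in the extra torus gives a filtered chain map between their complexes. By Theorem 1 for the diagram with the extra crossing, it induces the odd Khovanov saddle map on $E_1$, up to a sign in each bidegree.

*Unlinks.* Let $D_1$ be any diagram of the $k$-component unlink. Then $E_2'(D_1)\cong\Lambda^*\mathbb Z^k$ lies in filtration degree $0$. Its two extreme quantum degrees, $\Lambda^0$ and $\Lambda^k$, are infinite cyclic. Lemma 2.2 gives filtered chain maps
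$$\iota\colon\mathbb Z\to\mathcal C(D_1\sqcup O),\qquad\pi\colon\mathcal C(D_1\sqcup O)\to\mathbb Z$$
that induce the inclusion of $\Lambda^0$ and the projection to $\Lambda^k$.

### 7.2. Reidemeister moves

*Proof of Theorem 2.* By Proposition 5.2, it suffices to treat diagrams $D$ and $D'$ that differ by a Reidemeister move. Suppose that the move replaces a tangle $T$ with $2k$ endpoints by $T'$. Both are bridge tangles. So, if $\overline T$ denotes the reflection of $T$, then
$$D_1=\overline T\cup T'\qquad\text{and}\qquad D_2=\overline T\cup T$$
are diagrams of the $k$-component unlink.

Draw $D$ with $T$ at the end of a ribbon of $2k$ parallel strands. Draw $D_1$ beside it, with its two halves joined by a second such ribbon. Reconnecting the two ribbons by $2k$ nested oriented saddles turns $D\sqcup D_1$ into $D'\sqcup D_2$. The operations of Section 7.1 give a morphism of spectral sequences
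$$\Psi\colon E'(D)\xrightarrow{\ 1\otimes\iota\ }E'(D\sqcup D_1)\xrightarrow{\text{ saddles }}E'(D'\sqcup D_2)\xrightarrow{\ 1\otimes\pi\ }E'(D').$$

We claim that $\Psi$ is an isomorphism on the second page. Consider the following link cobordism $S$.

1. Create $D_1$, using the disks $T\times[0,1]$ followed by the given Reidemeister move.
2. Perform the saddles.
3. Remove $D_2$, using the disks $T\times[0,1]$.

The cobordism $S$ is the trace of the Reidemeister move with a zigzag bent into it. Straightening the zigzag is an isotopy, so $Kh_{\mathrm{odd}}(S)$ is an isomorphism by [MW1].

Since $T$ is a bridge tangle, the first stage can be presented by $k$ births and some Reidemeister moves, all disjoint from $D$. It therefore maps $Kh_{\mathrm{odd}}(D)$ isomorphically onto the summand
$$Kh_{\mathrm{odd}}(D)\otimes\Lambda^0\subset Kh_{\mathrm{odd}}(D\sqcup D_1),$$
which is singled out by the quantum grading of the second factor. The map $1\otimes\iota$ does the same.

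Likewise, the third stage and $1\otimes\pi$ are each the projection to $Kh_{\mathrm{odd}}(D')\otimes\Lambda^k$ followed by an isomorphism. The two middle stages agree up to a sign in each bidegree. So on the second page, $\Psi$ differs from $Kh_{\mathrm{odd}}(S)$ only by automorphisms of its source and target. This proves the claim.

It remains to remove the circle $O$. Choose a point $p\in D$ away from the move and a point $o\in O$, and put $\kappa=[p,o]$. Then
$$N_{D\sqcup O}\cong N_D\#(S^1\times S^2),$$
where $\kappa$ generates the first homology of the second summand. By Proposition 5.3,
$$E'(D)\cong E(D)\otimes\Lambda^*(\kappa),$$
and the same holds for $D'$.

On the first page, each constituent of $\Psi$ commutes with $\kappa$ up to sign. So on the second page, the isomorphism $\Psi$ induces an isomorphism between the cokernels of $\kappa$. That induced map is the second page of the composite
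$$E(D)\to E'(D)\xrightarrow{\ \Psi\ }E'(D')\to E(D'),$$
in which the first arrow is the inclusion of $E(D)\otimes1$ and the last is the projection to $E(D')\otimes1$. A morphism of spectral sequences that is an isomorphism on $E_2$ is an isomorphism on all later pages. ∎

**Remark 7.1.** The proofs use only that the signs $\eta$ and $s$ are universal, and we have not determined them. Nor do we claim that the higher differentials are homogeneous for the $\delta$-grading, or that the spectral sequence agrees with Beier's.
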